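# QUIVER VARIETIES AND QUOTIENTS OF YANGIANS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the image and the kernel of Varagnolo's homomorphism [19] from the Yangian of type $ADE$ to the convolution algebra of quiver varieties, with scalars extended to the equivariant parameters. The image is the pure part of the convolution algebra. The kernel is generated by an explicit commutative family of relations. We also show that the pure part can be a proper subalgebra, and that it can have torsion.

## 1. The algebra $\mathbf Y^{\mathbf w}$.

Let $\mathfrak g$ be a simple Lie algebra of type $ADE$, with Cartan matrix $(a_{kl})_{k,l\in I}$, simple roots $\alpha_k$ and fundamental weights $\omega_k$. Its Yangian $\mathbf Y$ is the $\mathbb C[\hbar]$-algebra with generators $\mathbf x^\pm_{k,r},\mathbf h_{k,r}$ ($k\in I$, $r\ge0$), subject to the Serre relations [19, (1.5)] and to
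$$[\mathbf h_{k,r},\mathbf h_{l,s}]=0,\qquad[\mathbf h_{k,0},\mathbf x^\pm_{l,s}]=\pm a_{kl}\mathbf x^\pm_{l,s},\qquad[\mathbf x^+_{k,r},\mathbf x^-_{l,s}]=\delta_{kl}\mathbf h_{k,r+s},$$
$$[\mathbf y_{k,r+1},\mathbf x^\pm_{l,s}]-[\mathbf y_{k,r},\mathbf x^\pm_{l,s+1}]=\pm\tfrac{\hbar}{2}a_{kl}(\mathbf y_{k,r}\mathbf x^\pm_{l,s}+\mathbf x^\pm_{l,s}\mathbf y_{k,r})\qquad(\mathbf y=\mathbf h,\ \mathbf x^\pm).$$
It is graded by $\deg\mathbf x^\pm_{k,r}=\deg\mathbf h_{k,r}=r$ and $\deg\hbar=1$, and $\mathbf Y/\hbar\mathbf Y=U(\mathfrak g[t])$. Let $*$ be the anti-involution which exchanges $\mathbf x^+_{k,r}$ with $\mathbf x^-_{k,r}$ and fixes $\mathbf h_{k,r}$.

Fix a dominant weight $\mathbf w=\sum w_k\omega_k$. Let $D_k(z)$ be a monic polynomial of degree $w_k$ with indeterminate coefficients, and let $R$ be the graded polynomial ring in $\hbar$ and these coefficients. Put $\mathbf Y_R=\mathbf Y\otimes_{\mathbb C[\hbar]}R$ and $\Lambda=R[\mathbf h_{k,r}]$.

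A sequence $\mathbf k=(k_1,\dots,k_n)$ in $I$, with $n\ge0$, defines an $R$-algebra map $\Lambda\to R[t_1,\dots,t_n]$, $g\mapsto g_{\mathbf k}$, by
$$1+\hbar\sum_r\mathbf h_{k,r}z^{-r-1}\ \mapsto\ \frac{D_k(z+\hbar)}{D_k(z)}\prod_{a=1}^n\frac{z-t_a-a_{kk_a}\hbar/2}{z-t_a+a_{kk_a}\hbar/2}.\tag{1.1}$$
Let $\zeta_{kl}(t)$ be $t(t-\hbar)$, $(t-\hbar/2)^{-1}$ or $1$, according as $a_{kl}=2,-1$ or $0$. Expand
$$g_{\mathbf k}\ \prod_aD_{k_a}(t_a)^{-1}\prod_{a<b}\zeta_{k_ak_b}(t_b-t_a)\tag{1.2}$$
for $|t_n|\gg\dots\gg|t_1|\gg1$. Let $\mathcal I$ be the set of $g\in\Lambda$ such that, for every $\mathbf k$, this expansion contains no monomial whose exponents are all negative. For $n=0$ this means $g_\emptyset=0$. Put
$$\mathbf Y^{\mathbf w}=\mathbf Y_R/\mathbf Y_R\,\mathcal I\,\mathbf Y_R.$$

For a dominant weight $\mu=\sum\mu_k\omega_k$, the Weyl module $\mathsf W(\mu)$ is the universal $\mathfrak g[t]$-module generated by a vector of weight $\mu$ which is killed by the $\mathbf x^+_{k,r}$, the $\mathbf h_{k,r+1}$ and the $(\mathbf x^-_{k,0})^{\mu_k+1}$.

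## 2. Quiver varieties.

We keep the conventions of [19] and usually omit $\mathbf w$. For $\mathbf v=\sum v_k\alpha_k$, let $T(\mathbf v)$ be the smooth quiver variety of stable triples $(B,i,j)$, and let $T=\bigsqcup T(\mathbf v)$. Let $\pi:T\to N$ be the projective map to the union of the affine quiver varieties. Put
$$L=L(\mathbf w)=\pi^{-1}(0),\qquad Z=T\times_NT,\qquad G=G_{\mathbf w}\times\mathbb C^\times.$$
We identify $R$ with $H_G(pt)$, so that $\hbar=c_1(q^2)$ and the roots of $D_k$ are the Chern roots of $\mathcal W_k$.

The maps $B,i,j$ give a complex of tautological bundles
$$\mathcal V_k\xrightarrow{\ \sigma_k\ }\mathcal E_k\xrightarrow{\ \tau_k\ }q^2\mathcal V_k,\qquad\mathcal E_k=\mathcal W_k\oplus\bigoplus_{a_{kl}=-1}q\mathcal V_l,$$
with $\sigma_k$ injective. Put $\mathcal F_k=q^{-2}(\mathcal E_k-\mathcal V_k-q^2\mathcal V_k)$, and let $\varepsilon_k(x)$ be the corank of $\tau_k$ at $x\in T$.

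Let $C_k^{(m)}\subset T(\mathbf v-m\alpha_k)\times T(\mathbf v)$ be the variety of pairs whose first member is a subrepresentation of the second. It is smooth and Lagrangian, and it carries the rank $m$ bundle $\mathcal Q=\mathcal V^2_k/\mathcal V_k^1$.

We need the following results. They are in [15], [16], unless another source is given.

**(2.1)** The set $\Omega$ of $\mathbf v$ with $T(\mathbf v)\ne\emptyset$ consists of those $\mathbf v$ for which $\mathbf w-\mathbf v$ is a weight of the simple module of highest weight $\mathbf w$. We call $\mathbf v\in\Omega$ *dominant* if $\mathbf w-\mathbf v$ is dominant. In general, $\mathbf v^+\le\mathbf v$ denotes the dominant element such that $\mathbf w-\mathbf v^+$ is conjugate to $\mathbf w-\mathbf v$.

**(2.2)** The open set $O_{\mathbf v}\subset T(\mathbf v)$ where all the $\varepsilon_k$ vanish is nonempty exactly when $\mathbf v$ is dominant. The map $\pi$ embeds it in $N$. We have $N=\bigsqcup O_{\mathbf v}$ and $\pi^{-1}(O_{\mathbf v})\cap T(\mathbf v)=O_{\mathbf v}$. For $x\in O_{\mathbf v}$ there is an isomorphism $\pi^{-1}(x)\simeq L(\mathbf w-\mathbf v)$ which shifts dimension vectors by $\mathbf v$ [16, 3.3.2]. In particular $\pi(T(\mathbf v^1))$ is the union of the $O_{\mathbf v}$ with $\mathbf v\le(\mathbf v^1)^+$.

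**(2.3)** Through $C_k^{(m)}$, the locus $\{\varepsilon_k=m\}\subset T(\mathbf v)$ is the Grassmann bundle of $m$-planes $\mathcal Q\subset\operatorname{Ker}\tau_k/\operatorname{Im}\sigma_k$ over the open set $\{\varepsilon_k=0\}\subset T(\mathbf v-m\alpha_k)$.

**(2.4)** The homology of $L$ is spanned by algebraic cycles, and $L$ is homotopy equivalent to $T$. Thus $H_G(T)$ and $H^G(L)$ are free $R$-modules, dual to each other. The $R$-algebra $H_G(T(\mathbf v))$ is generated by the Chern classes of the $\mathcal V_k$ [13].

**(2.5)** We have $\dim H_*(L(\mu))=\dim\mathsf W(\mu)$ for every dominant $\mu$ [10].

## 3. Equivariant homology and its pure part.

Homology means Borel–Moore homology with complex coefficients. For a $G$-variety $X$, the mixed Hodge structure on $H_n^G(X)$ has weights $\ge-n$. Let $PH^G_n(X)$ be its subspace of weight $-n$, and call $PH^G(X)=\bigoplus_nPH_n^G(X)$ the *pure part*. It contains the classes of equivariant algebraic cycles. It is preserved by proper direct images, refined pull-backs and Chern classes, and hence by convolution.

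For $X_1\subset X$ closed, the long exact sequence and the strictness of the weight filtration give an exact sequence
$$PH^G(X_1)\to PH^G(X)\to PH^G(X\setminus X_1)\to0.\tag{3.1}$$
Consequently, the pure part of a finite union of closed subsets is spanned by the images of their pure parts.

Let $\mathcal L$ be the direct image under $\pi$ of the dualizing complex of $T$. For a locally closed $G$-stable subset $\iota:O\hookrightarrow N$, let $Z_O$ be the part of $Z$ over $O$. Then
$$H^G(Z_O)=H_G\bigl(O,\ \iota^!\mathcal L\otimes^!\iota^!\mathcal L\bigr).\tag{3.2}$$
Left and right convolution by $H^G(Z)$ are induced by morphisms of complexes on the first and on the second factor [4, 8.6]. So they commute with the maps in the long exact sequence of a closed subset of $O$.

## 4. Statement of the Result.

Varagnolo's theorem [19, §4] gives an $R$-algebra homomorphism
$$\Phi:\mathbf Y_R\to H^G(Z).$$
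It sends $\mathbf x^+_{k,r}$ to $x^+_{k,r}=\sum\pm c_1(\mathcal Q)^r\cap[C_k^{(1)}]$, and $\mathbf x^-_{k,r}$ to the transposed sum $x^-_{k,r}$. In both sums the signs depend only on the component. It sends $g\in\Lambda$ to $\Delta_*\bar g$, where $\Delta$ is the diagonal. Here $\bar g\in H_G(T)$ is obtained on $T(\mathbf v)$ by evaluating $g_{\mathbf k}$, with $\sum\alpha_{k_a}=\mathbf v$, at the Chern roots of the $\mathcal V_l$.

**Theorem.** *For every type $ADE$ and every $\mathbf w$, the map $\Phi$ induces an isomorphism*
$$\mathbf Y^{\mathbf w}\ \xrightarrow{\ \sim\ }\ PH^G(Z).$$
*Thus the image of $\Phi$ is the pure part, which is also the span of the equivariant algebraic cycles, and the kernel of $\Phi$ is the two-sided ideal generated by $\mathcal I$.*

One might hope that the image is all of $H^G(Z)$. One might also hope that the kernel is the annihilator of $H^G(T)$, as it is for $\mathfrak{sl}_2$ by the lemma in [19, §5]. Both statements are false.

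**Proposition.**

*(a) For $\mathfrak g=\mathfrak{sl}_{96}$ and $\mathbf w=24\omega_4$ we have $PH^G(Z)\ne H^G(Z)$. So $\Phi$ is not surjective.*

*(b) For $\mathfrak g=\mathfrak{sl}_8$ and $\mathbf w=5\omega_4$, the $R$-module $PH^G(Z)$ has nonzero torsion. So $\mathbf Y^{\mathbf w}$ does not act faithfully on $H^G(T)$.*

**Remark 1.** For $U(\mathfrak g)$ and the top homology of $Z$, surjectivity is due to Nakajima [15, 10.15]. In $K$-theory he noted that his homomorphism is neither injective nor surjective. He suggested that a modified algebra should map onto the $K$-group of a suitable subset of $Z$, modulo torsion [16, Remark 12.2.2]. The Theorem gives a homological form of this, keeps the torsion, and determines the kernel.

For $\mathfrak{sl}_n$ and $\mathbf w=r\omega_1$, which is the setting of [8], the $O_{\mathbf v}$ are nilpotent orbits. Lemma 2 below then shows that $H^G(Z)$ is pure, so we get a presentation of the whole convolution algebra for all $n,r$. Brundan and Ivanov [2] computed the kernel of the analogous map to the degenerate affine Schur algebra for $n>r$. Fujita [5] compared the module categories of the quantum loop algebra and of the convolution algebra for certain graded quiver varieties with finitely many orbits. Our filtration is modelled on the heredity chains used there.

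Residue conditions such as (1.2) are standard for shuffle algebras, see [17]. The ring $\Lambda/\mathcal I$ turns out to be $H_G(T)$. This ring also has a Coulomb branch description [9], [18], which we do not use.

**Remark 2.** The description of the image extends to any symmetric Kac–Moody algebra, with the $\mathbb C^\times$-action of [16]. Let $Z^\circ\subset Z$ be the closed set of pairs which have a common framed subrepresentation with nilpotent quotients. In type $ADE$ we have $Z^\circ=Z$. *Then $PH^G(Z^\circ)$ is spanned by products of components of the $x^\pm_{k,r}$ and of tautological classes on the diagonal.* We do not determine the kernel in this generality.

## 5. Proof of the Result.

We filter both algebras by the strata of $N$ and compare the subquotients. The long exact sequences of this filtration do not split, and the main point is to control their boundary maps. Lemma 3 does this by a reduction to $\mathfrak{sl}_2$.

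*Hecke correspondences.* The first lemma adapts the argument of [16, 13.3.1].

**Lemma 1.** *Let $G_1$ be $G$ or the trivial group, and let $X_0$ be a $G_1$-variety. Let $X\subset T\times X_0$ be closed and $G_1$-stable. Assume that $(x^1,x)\in X\Leftrightarrow(x^2,x)\in X$ whenever $(x^1,x^2)$ lies in some $C_l^{(1)}$. Then the image of $PH^{G_1}(X\cap\{\varepsilon_k\ge1\})$ in $PH^{G_1}(X)$ lies in $\sum_rx^-_{k,r}\star PH^{G_1}(X)$.*

*Proof.* The intersection which defines $x^-_{k,r_1}\star\dots\star x^-_{k,r_m}$ is clean. It is the bundle of complete flags in $\mathcal Q$ over $C_k^{(m)}$, and its excess bundle is the relative cotangent bundle, up to a power of $q$ (see [16, 12.1] and [19, (5.2)]). So the product is the transpose of $f(\mathcal Q)\cap[C_k^{(m)}]$, where $f$ is a symmetric polynomial with
$$f\equiv\pm\sum_{w\in S_m}t_{w(1)}^{r_1}\cdots t_{w(m)}^{r_m}\pmod\hbar.$$
These polynomials span all symmetric polynomials over $\mathbb C[\hbar]$.

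Convolution with such a class takes $\gamma\in PH^{G_1}(X)$ to a pure class on $X\cap\{\varepsilon_k\ge m\}$. By (2.3), its restriction to $\{\varepsilon_k=m\}$ is $f(\mathcal Q)$ times the pull-back of $\gamma|_{\varepsilon_k=0}$. By (3.1) and the Grassmann bundle formula, these restrictions span $PH^{G_1}(X\cap\{\varepsilon_k=m\})$. We conclude by descending induction on $m\ge1$, using (3.1). $\square$

*The ideal $\mathcal I$.* Formula (1.1) expresses $\mathbf h_{k,r}$ as $-\sum_la_{kl}p_{l,r}$ plus a polynomial over $R$ in lower power sums, where $p_{l,r}=\sum_{k_a=l}t_a^r$. The Cartan matrix is invertible, so the $p_{l,r}$ can be viewed as free generators of $\Lambda$ over $R$, as in [7]. By (2.4), the map $\Lambda\to H_G(T)$, $g\mapsto\bar g$, is surjective.

The relations between $\mathbf h$ and $\mathbf x^\pm$ say that $g\,\mathbf x^\pm_{k,r}=\sum_s\mathbf x^\pm_{k,r+s}\,g_s$, where $\sum g_st^s$ is obtained from $g$ by the substitution $p_{k,m}\mapsto p_{k,m}\mp t^m$. Indeed, for $g=\mathbf h_{l,m}$ this is the solved form of those relations, and the property is multiplicative in $g$. In particular,
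$$[p_{l,m},\mathbf x^\pm_{k,r}]=0\qquad(l\ne k).\tag{5.1}$$

We claim that $\mathcal I$ is the kernel of $g\mapsto\bar g$. In the bundle of lines $\mathcal Q\subset\mathcal E_k/\mathcal V_k$ over $T(\mathbf v-\alpha_k)$, the variety $C_k^{(1)}$ is the zero locus of $\tau_k:\mathcal Q\to q^2\mathcal V_k$, and it has the expected dimension. Write $\chi(\mathcal V)$ for the monic polynomial in $t$ whose roots are the Chern roots of $\mathcal V$. Then the direct image of $f(c_1(\mathcal Q))\cap[C_k^{(1)}]$ is, up to sign, the coefficient of $t^{-1}$ in
$$f(t)\,\chi(\mathcal V_k)\,\chi(q^2\mathcal V_k)/\chi(\mathcal E_k).$$
By iteration, the pairing of $\bar g$ with $x^-_{k_n,r_n}\star\dots\star x^-_{k_1,r_1}\star[T(0)]$ is, up to sign, the coefficient of $\prod t_a^{-r_a-1}$ in (1.2). These classes span $H^G(L)$ over $R$, by Lemma 1 and (2.4). The claim follows by duality.

Write $\mathcal A=\mathbf Y^{\mathbf w}$. We now have a map $\Phi:\mathcal A\to PH^G(Z)$. The algebra $\mathcal A$ contains $H_G(T)=\bigoplus_{\mathbf v\in\Omega}H_{\mathbf v}$, where $H_{\mathbf v}=H_G(T(\mathbf v))$ has unit $1_{\mathbf v}$. Put $1_{\mathbf v}=0$ for $\mathbf v\notin\Omega$. Then $\mathbf x^\pm_{k,r}1_{\mathbf v}=1_{\mathbf v\mp\alpha_k}\mathbf x^\pm_{k,r}$. So the $\mathbf x^\pm_{k,0}$ are nilpotent in $\mathcal A$, and products of their exponentials conjugate $1_{\mathbf v}$ to $1_{\mathbf v^+}$.

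*One stratum.* Let $\mathbf v$ be dominant, and put $\mu=\mathbf w-\mathbf v$ and $O=O_{\mathbf v}$. Choose a set $\mathcal U$ of monomials in the $\mathbf x^-_{k,r}$ which gives a basis of $\mathsf W(\mu)$.

**Lemma 2.** *The map*
$$H^G(O)^{\mathcal U\times\mathcal U}\to H^G(Z_O),\qquad(\gamma_{uu'})\mapsto\sum u\star\Delta_*\gamma_{uu'}\star u'^*,$$
*is bijective. It respects the weight filtrations, up to Tate twists.*

*Proof.* Let $x\in O$. The homology of $\pi^{-1}(x)$ is pure by (2.2) and (2.4). The point $x$ is the only point of this fibre where all the $\varepsilon_k$ vanish. By Lemma 1, the $\mathfrak g[t]$-module $H_*(\pi^{-1}(x))$ is therefore generated by $[x]$. It is then a quotient of $\mathsf W(\mu)$, and it equals $\mathsf W(\mu)$ by (2.5). So the $u\star[x]$, $u\in\mathcal U$, form a basis.

Convolution with the $u\in\mathcal U$ defines a morphism from a sum of shifted dualizing complexes of $O$ to $\iota^!\mathcal L$. We have just seen that it is an isomorphism on every costalk. Hence it is an isomorphism. Apply this to both factors of (3.2). The last assertion holds because the convolutions are by algebraic classes. $\square$

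*The filtration.* Number the dominant elements $\mathbf v^{(1)},\mathbf v^{(2)},\dots$ so that smaller elements come first. Let $Z_s$ be the part of $Z$ over the first $s$ strata; it is closed by (2.2). Let $e_s$ be the sum of the $1_{\mathbf v}$ with $\mathbf v^+\in\{\mathbf v^{(1)},\dots,\mathbf v^{(s)}\}$. Put
$$\mathcal M_s=\mathcal Ae_s\otimes_{e_s\mathcal Ae_s}e_s\mathcal A,\qquad\mathcal M_0=0,$$
and let $\mathrm m:\mathcal M_s\to\mathcal A$ be the multiplication. If $1_{\mathbf v}$ occurs in $e_s$, then $T\times_NT(\mathbf v)\subset Z_s$. So convolution with supports defines a bimodule map
$$\theta_s:\mathcal M_s\to PH^G(Z_s),\qquad a\otimes b\mapsto\Phi(a)\star\Phi(b).$$
We shall prove that every $\theta_s$ is bijective. For the last value of $s$ we have $e_s=1$, and this is the Theorem.

From now on put
$$\mathbf v=\mathbf v^{(s)},\qquad O=O_{\mathbf v},\qquad S=T(\mathbf v)\setminus O,\qquad J=\mathcal Ae_{s-1}\mathcal A.$$
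Note that $\mathbf x^+_{k,r}1_{\mathbf v}\in J$. For $\beta\in PH^G(S)$, let $\bar\beta\in H_{\mathbf v}$ be its image under direct image and Poincaré duality.

**Lemma 3.** *For every $\beta\in PH^G(S)$ there is $\xi\in1_{\mathbf v}\mathcal M_{s-1}1_{\mathbf v}$ such that*
$$\theta_{s-1}(\xi)=\Delta_*\beta\ \text{ in }PH^G(Z_{s-1}),\qquad\mathrm m(\xi)=\bar\beta\ \text{ in }\mathcal A.$$

*Proof for $\mathfrak{sl}_2$.* Here $T(\mathbf v)=T^*\mathrm{Gr}_d(n)$ and $\mu=n-2d\ge0$. The stratum $O$ is the orbit of square zero matrices of rank $d$.

The ring $H_{\mathbf v}$ is a polynomial ring on $\hbar$, the Chern classes of $\mathcal V$, and the $c_m(\mathcal F)$ with $1\le m\le n-d$. The stabilizer of a point of $O$ has Levi factor $GL_d\times GL_\mu\times\mathbb C^\times$. So the kernel $K$ of $H_{\mathbf v}\to H_G(O)$ is generated by the $c_m(\mathcal F)$ with $m>\mu$, and $H_{\mathbf v}/K$ has no $\hbar$-torsion. Put $K_0=H_{\mathbf v}\cap J$. Then $K_0\subset K$, because $\Phi(J)$ vanishes over $O$.

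By the triangular decomposition,
$$(\mathbf x^+_1)^m(\mathbf x^-_0)^m\in g+\sum_r\mathbf Y\mathbf x^+_r\quad\text{for some }g\in\Lambda.$$
Modulo $\hbar$, the class of $\mathbf h_r$ is the $r$-th power sum of the Chern roots of $\mathcal F$. So Garland's identity [3, Lemma 1.3] says that $\bar g\equiv(m!)^2c_m(\mathcal F)$ modulo $\hbar$.

If $m>\mu$, then $(\mathbf x_0^-)^m1_{\mathbf v}\in J$, because $\mu-2m<-\mu$. Hence $\bar g1_{\mathbf v}\in K_0$. It follows that $K\subset K_0+\hbar H_{\mathbf v}$. Since $H_{\mathbf v}/K$ has no $\hbar$-torsion, $K=K_0+\hbar K$, and so $K=K_0$ by induction on the degree.

Thus $\bar\beta=\mathrm m(\xi)$ for some $\xi\in1_{\mathbf v}\mathcal M_{s-1}1_{\mathbf v}$. The classes $\theta_{s-1}(\xi)$ and $\Delta_*\beta$ have the same image in $H^G(Z)$. All the strata have even equivariant homology, so by Lemma 2 the map $H^G(Z_{s-1})\to H^G(Z)$ is injective. The two classes are therefore equal.

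*Proof in general.* We use the reduction to rank one of [16, 11.3] and [19, §5], keeping track of supports. Fix $k$ and the spaces $V_l$ for $l\ne k$. Let $E$ be the fibre of $\mathcal E_k$. A prime will denote an object attached to $\mathfrak{sl}_2$ with framing $E$.

A triple $(B,i,j)$ consists of $\sigma_k,\tau_k$ and a collection $y$ of remaining maps. The equation at $k$ is $\tau_k\sigma_k=0$. Stability means that $\sigma_k$ is injective and that $(\sigma_k\tau_k,y)$ satisfies an open condition. The equations at the other vertices also involve only $(\sigma_k\tau_k,y)$. Let $\mathcal B$ be the scheme of pairs in $\operatorname{End}(E)\times\{y\}$ satisfying this open condition and these equations. For a $G'$-variety $X$ over $N'$, put
$$\tilde X=(X\times_{\operatorname{End}(E)}\mathcal B)\big/\textstyle\prod_{l\ne k}GL(V_l).$$

Refined pull-back along the equations of $\mathcal B$ defines a map $\rho:H^{G'}(X)\to H^G(\tilde X)$. It commutes with proper direct images, smooth and refined pull-backs, and Chern classes [6, Ch. 6]. Hence it commutes with convolution with supports. For $X=T'(v_k)$ we get $\tilde X=T(\mathbf v)$, and the Hecke correspondences of $\mathfrak{sl}_2$ give the $C_k^{(1)}$. In these cases the intersections are transversal, so $\rho$ preserves fundamental classes.

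There is a parallel non-unital homomorphism $\varrho:\mathcal A'\to\mathcal A$. Let $e$ be the sum of the idempotents with the given $v_l$, $l\ne k$. Send $\mathbf x^\pm_r,\mathbf h_r$ to $\mathbf x^\pm_{k,r}e,\ \mathbf h_{k,r}e$, and send the coefficients of $D'$ to those of $\chi(\mathcal E_k)e$. By (5.1), these coefficients and $e$ commute with the $\mathbf x^\pm_{k,r}$. The ideal $\mathcal I'$ is sent to zero, because the induced map $\Lambda'\to H_G(T)$ factors through $H_{G'}(T')$. With the signs matched as in [19], we have $\Phi\varrho=\rho\Phi'$.

Put $d=v_k$, and let $S'\subset T'(d)$ be the locus $\{\varepsilon\ge1\}$. Take $\beta'\in PH^{G'}(S')$, and let $\xi'=\sum a\otimes b$ be given by the rank one case. The idempotents through which $\xi'$ passes correspond to elements $\mathbf v-m\alpha_k$ with $m>0$, or to their reflections at $k$. These occur in $e_{s-1}$ or are zero. Likewise, the part of $\tilde Z'$ where $\sigma_k\tau_k$ has rank $<d$ maps to $Z_{s-1}$. Hence $\xi=\sum\varrho(a)\otimes\varrho(b)$ proves the lemma for $\beta=\rho(\beta')$.

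The classes $\beta$ for which the lemma holds form an $H_{\mathbf v}$-submodule. It remains to see that the $\rho(\beta')$, for varying $k$, generate $PH^G(S)$. Since $S=\bigcup_k\{\varepsilon_k\ge1\}$, we may fix $k$.

By (2.3), (2.4) and (3.1), the pure part of $\{\varepsilon_k=m\}$ is generated over $H_{\mathbf v}$ by the classes $f(\mathcal Q)\cap[\{\varepsilon_k=m\}]$, with $f$ symmetric. Each of these is the image under $\rho$ of the same class in rank one, because $\rho$ commutes with pull-back to Grassmann bundles. By (3.1), that class extends to a pure class on $\{\varepsilon\ge m\}\subset S'$. Descending induction on $m$ finishes the proof. $\square$

*The induction.* Assume that $\theta_{s-1}$ is bijective. Let $\overline{\mathcal M}$ be the cokernel of $\mathcal M_{s-1}\to\mathcal M_s$. We have a commutative diagram with exact rows
$$\begin{matrix}\mathcal M_{s-1}&\to&\mathcal M_s&\to&\overline{\mathcal M}&\to&0\\ \downarrow&&\downarrow&&\downarrow\bar\theta\\ PH^G(Z_{s-1})&\to&PH^G(Z_s)&\to&PH^G(Z_O)&\to&0.\end{matrix}$$

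We first show that $\bar\theta$ is bijective. Each idempotent occurring in $e_s-e_{s-1}$ is conjugate to $1_{\mathbf v}$. So $\overline{\mathcal M}$ is spanned by $\mathcal A1_{\mathbf v}\otimes1_{\mathbf v}\mathcal A$. The subspaces $J1_{\mathbf v}\otimes1_{\mathbf v}\mathcal A$ and $\mathcal A1_{\mathbf v}\otimes1_{\mathbf v}J$ vanish in $\overline{\mathcal M}$.

The space $\mathcal A1_{\mathbf v}/J1_{\mathbf v}$ is a graded right $H_{\mathbf v}$-module. Modulo the positive degree part of $H_{\mathbf v}$, it becomes a $\mathfrak g[t]$-module which is a quotient of $\mathsf W(\mu)$. By Nakayama's lemma, it is generated by $\mathcal U$ over $H_{\mathbf v}$. Applying $*$ on the other side, we see that every element of $\overline{\mathcal M}$ can be written as
$$\sum ug_{uu'}\otimes u'^*,\qquad g_{uu'}\in H_{\mathbf v}.$$
Its image under $\bar\theta$ is $\sum u\star\Delta_*(g_{uu'}|_O)\star u'^*$.

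By Lemma 2 and (3.1), $\bar\theta$ is surjective. If the image is zero, then every $g_{uu'}|_O$ is zero by Lemma 2. Then $g_{uu'}$ comes from $PH^G(S)$, so it lies in $J$ by Lemma 3. Thus $\bar\theta$ is injective.

It follows that $\theta_s$ is surjective. It also follows that any $\eta\in\operatorname{Ker}\theta_s$ is the image of some $\eta_0\in\mathcal M_{s-1}$. The class $\theta_{s-1}(\eta_0)$ vanishes in $H^G(Z_s)$, so it is a boundary $\partial\gamma$ with $\gamma\in H^G(Z_O)$. Write $\gamma$ as in Lemma 2. Since $\partial$ commutes with convolution and with $\Delta_*$,
$$\theta_{s-1}(\eta_0)=\sum u\star\Delta_*\beta_{uu'}\star u'^*,\qquad\beta_{uu'}=\partial\gamma_{uu'}\in H^G(S).$$
By strictness of the weight filtration, we may choose $\gamma$ so that the $\beta_{uu'}$ are pure. They are boundaries for the pair $(T(\mathbf v),S)$, so $\bar\beta_{uu'}=0$.

Lemma 3 and the injectivity of $\theta_{s-1}$ now give $\eta_0=\sum u\,\xi_{uu'}u'^*$, with $\xi_{uu'}\in1_{\mathbf v}\mathcal M_{s-1}1_{\mathbf v}$ and $\mathrm m(\xi_{uu'})=0$. Finally, $\mathrm m$ is injective on $1_{\mathbf v}\mathcal M_s1_{\mathbf v}$, because $1_{\mathbf v}$ occurs in $e_s$. So the $\xi_{uu'}$ vanish in $\mathcal M_s$, and $\eta=0$. The Theorem is proved. $\square$

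*Remark 2.* Lemma 1, (2.3) and the result of [13] hold for any graph without loops. The set $Z^\circ$ satisfies the hypothesis of Lemma 1 in each factor. The locus in $Z^\circ$ where all the $\varepsilon_k$ vanish on both factors is an open subset of the diagonal. Its pure part is spanned by tautological classes, by [13] and (3.1). Now apply Lemma 1 to both factors, and use induction on the sum of the two dimension vectors. $\square$

## 6. Proof of the Proposition.

*Part (a).* Say that $H_j$ has *defect* $e$ if its part of weight $e-j$ is nonzero. Suppose that $H^G(Z)$ is pure. Then the equivariant homology of $Z$ for a maximal torus of $G$ is pure too, and this torus has rank $25$. For a subtorus $\mathbb T_1\subset\mathbb T_2$ of corank one, the Gysin sequence
$$H_j^{\mathbb T_2}(Z)\to H_j^{\mathbb T_1}(Z)\to H_{j+1}^{\mathbb T_2}(Z)(-1)$$
shows that the largest defect grows by at most one. So all the defects of $H_*(Z)$ would be at most $25$. We shall find the defect $43$.

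Put $n=96$, $\ell=n(n-1)/2$ and $\nu=(4^{24})$. Let $\mathcal N\subset\mathfrak{gl}_n$ be the nilpotent cone. Let $\Sigma\subset\mathcal N$ be the Slodowy slice at an element of Jordan type $\nu$, and put $2d=\dim\Sigma$. For $\mathbf v=\mathbf w$, the map $T(\mathbf v)\to\pi(T(\mathbf v))$ is the Springer resolution of $\Sigma$ [11].

For a partition $\kappa$ of $n$, let $P_\kappa$ be a parabolic subgroup of type $\kappa$, and put $\mathcal N_\kappa=\mathcal N\cap\operatorname{Lie}P_\kappa$. Let $\mathcal S_\kappa$ be the direct image to $\mathcal N$ of the constant sheaf on the variety of pairs ($x\in\mathcal N$, an $x$-stable flag of type $\kappa$). It is a direct summand of the Springer complex
$$\mathcal S_{(1^n)}=\bigoplus_\lambda\mathsf V_\lambda\otimes\mathcal C_\lambda$$
[1]. Here $\mathcal C_\lambda$ is the shifted intersection complex of the orbit $\lambda$, and $\mathsf V_\lambda$ is the irreducible $S_n$-module, with $\mathsf V_{(n)}$ trivial. Put
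$$\mathcal K=\mathcal S_{(48,48)}\otimes\mathcal S_{(32,32,32)}.$$
Then $H_c(\Sigma,\mathcal K)$ is a direct summand of $H_c(Z)$. So it suffices to show that $H_c^{2d+43}(\Sigma,\mathcal K)$ has a nonzero part of weight $2d$.

We use two standard facts of Springer theory.

1. $H^j_c(\Sigma,\mathcal C_\lambda)$ is pure of weight $j$ and vanishes for $j<2d$. For $j=2d$ it is nonzero exactly when $\lambda=\nu$.
2. $H_c^j(\mathcal N_\kappa,\mathcal C_\lambda)$ is pure of weight $j$ and vanishes for $j<2\ell$. For $j=2\ell$ it is the multiplicity space of the sign character of $S_\kappa$ in $\mathsf V_\lambda$, which is nonzero exactly when $\lambda^t\ge\kappa$. For $\kappa=(1^n)$ it vanishes unless $j=2\ell$.

The first follows from the purity of Springer fibres and semismallness. The second follows from the fact that parabolic restriction of $\mathcal C_\lambda$ corresponds to restriction of $\mathsf V_\lambda$ to $S_\kappa$.

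Equivariant perverse sheaves on $\mathcal N$ are semisimple. So, as mixed Hodge modules, the perverse cohomology objects of $\mathcal K$ have the form $\bigoplus_\lambda\mathcal C_\lambda\otimes U^i_\lambda$, with mixed Hodge structures $U_\lambda^i$. For $X=\Sigma$ or $X=\mathcal N_\kappa$ we get a spectral sequence
$$\bigoplus_\lambda H^j_c(X,\mathcal C_\lambda)\otimes U^i_\lambda\ \Rightarrow\ H_c^{i+j}(X,\mathcal K).\tag{6.1}$$
Let $F$ be the variety of pairs of flags of types $(48,48)$ and $(32,32,32)$. Then $H_c(\mathcal N_\kappa,\mathcal K)=H_c(X_\kappa)$, where $X_\kappa\subset\mathcal N_\kappa\times F$ is the set of pairs $(x,f)$ such that $x$ preserves $f$.

First take $\kappa=(1^n)$. By Rosenlicht's theorem, $F$ has a stratification whose strata have geometric quotients by the unipotent radical of $P_\kappa$. The part of $X_\kappa$ over an orbit of dimension $o$ is a vector bundle of rank $\ell-o$ over $\mathbb C^o$. So $H_c(X_\kappa)$ has weights $\ge2\ell$. By (6.1) and fact 2, all the $U^i_\lambda$ have weights $\ge0$.

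Write $\operatorname{gr}_m$ for the part of weight $m$. The lowest weight in (6.1) is now concentrated in one column, so
$$\operatorname{gr}_{2d}H_c^{2d+i}(\Sigma,\mathcal K)\simeq\operatorname{gr}_0U^i_\nu,\qquad\operatorname{gr}_{2\ell}H_c^{2\ell+i}(X_\kappa)\simeq\bigoplus_\lambda\operatorname{Hom}_{S_\kappa}(\mathrm{sgn},\mathsf V_\lambda)\otimes\operatorname{gr}_0U^i_\lambda.\tag{6.2}$$

Next let $\kappa$ have at most four parts. The $P_\kappa$-orbits in $F$ are the isomorphism classes of triples of flags with $2$, $3$ and $4$ steps, of the given types. These are representations of the quiver $E_7$, oriented towards its trivalent vertex, with injective maps [12]. They are the sums $M=\bigoplus M_\beta^{m_\beta}$ of the given dimension vector, where $\beta$ runs over the positive roots which involve that vertex. Put $m=\sum m_\beta$.

The part of $X_\kappa$ over the orbit of $M$ is a bundle over $P_\kappa/\operatorname{Aut}M$. Its fibre is the nilpotent cone of $\operatorname{End}M$, which has the compactly supported cohomology of an affine space of dimension $\dim\operatorname{End}M-m$. The base has the cohomology of $L_\kappa/L_M$, where $L_M=\prod GL_{m_\beta}$ and $L_\kappa\supset L_M$ is a Levi factor of $P_\kappa$.

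The space $L_\kappa/L_M$ is homotopy equivalent to a closed oriented manifold of dimension $\delta=\dim L_\kappa-\dim L_M$. Its top class has weight $\delta+n-m$, because the top class of a connected reductive group has weight equal to its dimension plus its rank. Classes of lower degree have lower weight, by Poincaré duality on that manifold.

So the lowest weight in the compactly supported cohomology of this part of $X_\kappa$ is
$$2(\dim P_\kappa-m)-(\delta+n-m)=2\ell+\sum m_\beta(m_\beta-1).$$
It occurs once, in a degree which exceeds it by $n-m$. Hence only multiplicity free $M$ contribute to $\operatorname{gr}_{2\ell}H_c(X_\kappa)$.

In $E_7$ there are $24,18,8,3$ positive roots with coefficient $1,2,3,4$ at the trivalent vertex. Since $24+36+24+12=96$, a multiplicity free $M$ must be the sum of all these $53$ indecomposables. The dimensions of this sum along the three arms are $(48)$, $(32,64)$ and $(24,48,72)$.

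So $\operatorname{gr}_{2\ell}H_c(X_\kappa)$ is zero unless $\kappa=(24^4)$. In that case it is a line, in degree $2\ell+96-53=2\ell+43$.

By (6.2), there is $\lambda$ with $\lambda^t\ge(24^4)$ and $\operatorname{gr}_0U_\lambda^{43}\ne0$. The partition $\lambda^t$ has at most four parts. Applying (6.2) with $\kappa=\lambda^t$ forces $\lambda^t=(24^4)$, that is, $\lambda=\nu$. The first formula in (6.2) now gives the defect $43$. $\square$

*Part (b).* For a point of $T$, let $A_1,A_2\in\operatorname{End}(V_4)$ be the loops through the vertices $3$ and $5$, with signs such that $A_2=A_1+ij$. Put
$$g(z)=1-j(z-A_1)^{-1}i,\qquad\text{so that}\qquad g(z)^{-1}=1+j(z-A_2)^{-1}i.$$
The map $g$ identifies $N$ with the set of $g\in1+z^{-1}\mathfrak{gl}_5[z^{-1}]$ of determinant $1$ such that $g$ and $g^{-1}$ have degree $\le4$ in $z^{-1}$ [14]. The same result applies to the subdiagrams $\{3,\dots,7\}$ and $\{1,\dots,5\}$. So the $T(\mathbf v)$ supported on these subdiagrams map onto the subsets $\deg g\le2$ and $\deg g^{-1}\le2$ respectively.

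Let $\mathbb T\subset G$ be the diagonal torus, and let $\mathbb T_0=\{(\operatorname{diag}(t^{-2},\dots,t^{-10}),t)\}$. The $\mathbb T_0$-fixed points of $N$ are the matrices $g=(u_{rs}z^{s-r})$ with $u$ lower unitriangular. Let $U_1\simeq\mathbb C^7$ be the set of $u$ with $u_{rs}=0$ for $r-s>2$. Put $U_2=U_1^{-1}$ and $\Gamma=U_1\cap U_2$.

By Borel's fixed point theorem, there are components $M_1,M_2$ of $T^{\mathbb T_0}$ which map onto $U_1,U_2$. The map $f:M_1\times M_2\to U_1\times U_2$ is a projective surjection of smooth varieties. Embed $\Gamma$ diagonally in $U_1\times U_2$. Then $f^{-1}(\Gamma)$ is open and closed in $Z^{\mathbb T_0}$. The refined pull-back
$$f^!:H^{\mathbb T}(\Gamma)\to H^{\mathbb T}(f^{-1}\Gamma)$$
is split injective. Indeed, if we multiply by a suitable power of a relatively ample class and apply $f_*$, we obtain a positive multiple of the identity.

On the open subset of $U_1$ where all the $a_r=u_{r+1,r}$ are nonzero, write $u_{r+2,r}=b_ra_ra_{r+1}$. The equations of $\Gamma$ become
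$$b_1+b_2=1,\qquad b_2+b_3=1,\qquad b_1b_3-b_1-b_2-b_3+1=0.$$
Their solutions are $b=(0,1,0)$ and $b=(1,0,1)$. So $\Gamma$ has two irreducible components $\Gamma_1,\Gamma_2$ which are graphs over the same $\mathbb T$-module $\mathbb C^4$, with coordinates $a_r$. Both pass through $u=1$. Hence the nonzero Euler class of $\mathbb C^4$ kills $\gamma=[\Gamma_1]-[\Gamma_2]$.

On the other hand, $\gamma$ restricts to $1$ on the open orbit of $\Gamma_1$, and the stabilizer of this orbit contains $\mathbb T_0$. So $\gamma$ is not killed by any product of characters which are nontrivial on $\mathbb T_0$. By the localization theorem, $f^!\gamma$ has nonzero image in $H^{\mathbb T}(Z)$. This image is a torsion element of
$$PH^{\mathbb T}(Z)=PH^G(Z)\otimes_RH_{\mathbb T}(pt).$$
Since $H_{\mathbb T}(pt)$ is free of finite rank over $R$, the module $PH^G(Z)$ has nonzero torsion. Torsion elements act by zero on the free module $H^G(T)$. $\square$
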